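\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\def\RR{{\mathbb{R}}}
\def\NN{{\mathbb{N}}}
\def\CC{{\mathbb{C}}}

\begin{document}

\title[Closed range and automatic continuity]{Triple homomorphisms with closed range and epimorphisms from C$^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $T$ be a triple homomorphism from a (complex) JB$^*$-triple or a (real) J$^*$B-triple into a Jordan-Banach triple. Fern\'andez-Polo, Garc\'es and Peralta showed that $T$ is bounded below if it is injective, and that its range is closed if it is continuous. We prove:
\begin{enumerate}
\item $T$ has closed range if and only if $T$ is continuous.
\item Every Jordan homomorphism from a JB$^*$-algebra onto a Jordan-Banach algebra is continuous.
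\end{enumerate}
In particular, every epimorphism from a C$^*$-algebra onto a Banach algebra is continuous. This removes the commutativity assumptions from theorems of J. Esterle and K.B. Laursen.
\end{abstract}

\maketitle

\section{Introduction}

I. Kaplansky \cite{Kap}, in the commutative case, and S.B. Cleveland \cite{Cle}, in general, proved that a monomorphism from a C$^*$-algebra into a normed algebra is bounded below, whether or not it is continuous. The same holds for JB$^*$-algebras, by results of A. Bensebah \cite{Ben} and of J. P\'erez, L. Rico and A. Rodr\'{\i}guez Palacios \cite{PRR}. Continuous triple monomorphisms on JB$^*$-triples were treated by K. Bouhya and A. Fern\'andez L\'opez \cite{BF}. Finally, F.J. Fern\'andez-Polo, J.J. Garc\'es and A.M. Peralta \cite[Theorem 17 and Corollary 7]{FGP} proved that a triple homomorphism from a JB$^*$-triple or a J$^*$B-triple into a normed Jordan triple is bounded below when it is injective, and has closed range when it is continuous.\smallskip

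Continuity itself is not automatic. Under the continuum hypothesis, H.G. Dales \cite{Da79} and J. Esterle \cite{Es78} constructed discontinuous homomorphisms from $C(K)$ for every infinite compact space $K$. Their restrictions to $C(K,\RR)$ are discontinuous triple homomorphisms. This leaves the converse of the closed range statement to be decided.\smallskip

\textbf{Problem $\mathbf{(Q)}$} \emph{Let $T$ be a triple homomorphism from a JB$^*$-triple or a J$^*$B-triple into a Jordan-Banach triple. If the range of $T$ is closed, must $T$ be continuous?}\smallskip

For injective $T$, an affirmative answer follows from \cite{FGP} and the open mapping theorem. The difficulty in general is that the kernel of $T$ is not known to be closed.\smallskip

The associative form of $(Q)$ is an old problem of automatic continuity theory: is every epimorphism from a C$^*$-algebra onto a Banach algebra continuous? J. Esterle \cite{Es80} proved this for commutative C$^*$-algebras, and K.B. Laursen for commutative ranges (see \cite{Lau} and the account in \cite{CR}). T.G. Cho and J.C. Rho \cite{CR} covered ranges whose radical $R$ is commutative or satisfies $\bigcap_n\overline{R^n}=\{0\}$. V. Runde \cite{Run} showed that an epimorphism from a C$^*$-algebra is continuous on the centre of its domain. We know of no earlier solution of the general problem.\smallskip

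We answer $(Q)$ affirmatively, for the whole class of triples considered in \cite{FGP} (Theorem \ref{t main}). The same argument settles the epimorphism problem for JB$^*$-algebras (Theorem \ref{t JB*}), and hence for C$^*$-algebras (Corollary \ref{c C*}). No additional axiom of set theory is used.\smallskip

The overall plan comes from the commutative theory, and in particular from \cite{Es80}: pass to a totally ordered quotient, and show that its divisibility properties are incompatible with completeness. Without commutativity, an inequality modulo a non-closed ideal does not directly give a factorization modulo that ideal. Our main tool is a division theorem which bridges this gap (Theorem \ref{t division}).\smallskip

In Section 2 we attach a JB-algebra to each element of a J$^*$B-triple and prove the operator inequalities we need. Section 3 studies homomorphisms with quasinilpotent values and contains the division theorem. In Section 4 a Baire category argument yields the main results.

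\section{Factorization in J$^*$B-triples and JB-algebras}

A (real) \emph{normed Jordan triple} is a real normed space $F$ with a continuous trilinear product $\{x,y,z\}=L(x,y)z$, symmetric in $x$ and $z$, such that
$$[L(a,b),L(x,y)]=L(\{a,b,x\},y)-L(x,\{b,a,y\}).$$
It is a \emph{Jordan-Banach triple} if it is complete. Complex triples are regarded as real ones, and triple homomorphisms need only be real linear. We write $N(F)$ for the norm of the product, $Q(x)y=\{x,y,x\}$, and $x^{[2n+1]}=L(x,x)^nx$. We use the standard identities (see \cite{Loos})
\begin{gather}
Q(Q(x)y)=Q(x)Q(y)Q(x),\label{eq fund}\\
Q(x)Q(y)=2L(x,y)^2-L(Q(x)y,y),\label{eq QQ}\\
L(x^{[m]},x^{[n]})=L(x^{[m+n-1]},x)\quad(m,n\text{ odd}).\label{eq pow}
\end{gather}
A Jordan algebra is a Jordan triple under $\{x,y,z\}=(x\circ y)\circ z+(z\circ y)\circ x-(x\circ z)\circ y$, and there we write $U_x$ for $Q(x)$. Conversely, for each $b\in F$, the formula $(x,y)\mapsto\{x,b,y\}$ defines a Jordan product on $F$ whose $U$-operators are $Q(x)Q(b)$.\smallskip

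A \emph{J$^*$B-triple} \cite{DR} is a real Jordan-Banach triple $E$ with $N(E)\le1$ and $\|x^{[3]}\|=\|x\|^3$, in which $L(x,x)$ has spectrum in $[0,\infty)$ and $L(x,y)-L(y,x)$ has spectrum in $i\RR$, for all $x,y$. Real and complex JB$^*$-triples are J$^*$B-triples, and so is every closed subtriple of a J$^*$B-triple. The closed subtriple $E_a$ generated by $a\in E$ can be identified isometrically with $C_0(S,\RR)$, where $S\subseteq(0,\|a\|]$, $S\cup\{0\}$ is compact, and $a$ is the function $t\mapsto t$ (see \cite{DR} and \cite[\S 2]{FGP}).

\begin{lemma}\label{l radius}
Let $T$ be a triple homomorphism from a J$^*$B-triple $E$ into a Jordan-Banach triple. Then $\limsup_n\|T(a^{[2n+1]})\|^{1/n}\le\|a\|^2$ for all $a\in E$.
\end{lemma}

\begin{proof}
Let $D$ be the restriction of $L(Ta,Ta)$ to $Z=\overline{T(E_a)}$. For $\lambda\in\CC$ with $|\lambda|\,\|a\|^2<1$, write $|1-\lambda t^2|^{-2}=1+f(t)g(t)$ with $f,g\in C_0(S,\RR)=E_a$. The bounded operator $1+L(Tf,Tg)$ is inverse to $(1-\lambda D)(1-\overline\lambda D)$ on $T(E_a)$, and hence on $Z$. So the spectral radius of $D$ is at most $\|a\|^2$. Since $T(a^{[2n+1]})=D^nTa$, the result follows.
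\end{proof}

A \emph{JB-algebra} is a real Jordan-Banach algebra $J$ in which $\|x\|^2=\|x^2\|\le\|x^2+y^2\|$. We refer to \cite{HS} for its functional calculus and its positive cone $J_+$. Each $U_x$ is a positive map. Two positive elements $x,y$ are \emph{orthogonal} if $x\circ y=0$, or equivalently $U_xy=0$. By the Shirshov-Cohn theorem \cite[Theorem 7.2.5]{HS}, a JB-algebra generated by two elements can be realized as a norm-closed Jordan algebra of self-adjoint operators on a Hilbert space.\smallskip

For complex JB$^*$-triples the next construction is well known \cite{BCZ}. We give a proof which covers J$^*$B-triples.

\begin{lemma}\label{l JB}
Let $a$ be an element of a J$^*$B-triple $E$. There is a closed subtriple $J$, with $a\in J\subseteq\overline{Q(a)E}$, which is a JB-algebra under a product inducing its triple product, and such that
\begin{equation}\label{eq sym}
\big(Q(e)^2+Q(e^2)\big)Q(e)E\subseteq J\qquad(e\in J).
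\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\|a\|\le1$. For $s>0$, let $a_s\in E_a$ be the function $t^s$. By \eqref{eq pow} and polynomial approximation, $L(hf,g)=L(f,hg)$ for $f,g\in C_0(S,\RR)$ and $h\in C(S\cup\{0\},\RR)$. Thus $L(a_s,a_{s'})$ depends only on $s+s'$. By \eqref{eq QQ}, so does $Q(a_s)Q(a_{s'})$.

The space $A=\overline{Q(a)E}$ contains every $a_s$, and $\{A,E,A\}\subseteq A$ by \eqref{eq fund}. For $x=Q(a)x'$ and $y=Q(a)y'$ we have
$$\{x,a_s,y\}=Q(a)\{x',a_{2+s},y'\},\qquad Q(a_s)x=Q(a_{1/2})Q(a_{1/2+s})x'.$$
Since $\|a_s\|\le1$, it follows that the limits
$$x\circ y=\lim_{s\to0}\{x,a_s,y\},\qquad x^\sharp=\lim_{s\to0}Q(a_s)x$$
exist in $A$ for all $x,y\in A$. As a bounded pointwise limit of Jordan products, $\circ$ makes $A$ a Jordan-Banach algebra, and $U_xy=Q(x)y^\sharp$. Letting $s\to0$ in the identities
$$Q(a_s)^2Q(a)=Q(a_{1+2s}),\qquad Q(a_s)\{x,a_{3s},y\}=\{Q(a_s)x,a_s,Q(a_s)y\}$$
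shows that $\sharp$ is an involutive automorphism of $A$. Its fixed point algebra $J$ contains $a$, and the product of $J$ induces the triple product of $E$. For $e\in J$ and $v\in Q(e)E\subseteq A$,
$$Q(e)^2v+Q(e^2)v=U_{e^2}(v+v^\sharp)\in J,$$
which is \eqref{eq sym}.

It remains to check the JB-axioms. The closed subalgebra $B$ generated by an element of $J$ is associative, and it is a J$^*$B-triple. Its norm is the spectral radius, because $\|y^3\|=\|y\|^3$. For a non-zero complex character $\varphi$ of $B$, the number $\varphi(y)^2$ lies in the spectrum of $L(y,y)|_B$, so $\varphi$ is real. Hence $B$ is isometrically isomorphic to a real $C_0$-space. In particular, $\|x^2\|=\|x\|^2$ on $J$, and every element of $J$ has real spectrum. The unitization of $J\oplus iJ$ is therefore a hermitian Jordan-Banach $*$-algebra. In such an algebra, a sum of two self-adjoint elements with non-negative spectra has non-negative spectrum \cite{AY}. With $\rho=\|x^2+y^2\|$, apply this to $\rho-x^2=(\rho-x^2-y^2)+y^2$ to get $\|x^2\|\le\rho$.
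\end{proof}

We need the following case of Furuta's inequality \cite{Fur}: if $0\le b\le a$ are Hilbert space operators and $r\ge0$, then
\begin{equation}\label{eq Furuta}
(a^{r/2}b^{r+2}a^{r/2})^{1/2}\le a^{r+1}.
\end{equation}
Part $(a)$ below is a standard factorization (compare \cite[Proposition 1.4.5]{Ped}). Part $(b)$ solves an operator equation in the manner of Pedersen and Takesaki \cite{PT}. Related comparisons of powers in non-closed ideals appear in \cite{GKT}.

\begin{lemma}\label{l factor}
Let $0\le b\le a$ in a JB-algebra $J$.
\begin{enumerate}[$(a)$]
\item If $0<\alpha<\frac12$, then $b=U_{a^\alpha}y$ for some $y\in J_+$.
\item If $r>0$, then $b^{r+2}=U_y(a^r)$ for some $y\in J_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in the JB-algebra generated by $a$ and $b$, realized on a Hilbert space.

$(a)$ Put $g_n(t)=t^{1/2-\alpha}(t+1/n)^{-1/2}$. For continuous $f$ we have $\|b^{1/2}f(a)\|\le\|a^{1/2}f(a)\|$. Hence $b^{1/2}g_n(a)$ converges in norm, and $b^{1/2}g_n(a)a^\alpha\to b^{1/2}$. Take $y=\lim_nU_{g_n(a)}b$. Note that $y$ vanishes on $\ker a$.

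$(b)$ By \eqref{eq Furuta} and $(a)$, we have $(a^{r/2}b^{r+2}a^{r/2})^{1/2}=a^{r/2}ya^{r/2}$, where $y\in J_+$ vanishes on $\ker a$. Squaring gives $a^{r/2}(b^{r+2}-ya^ry)a^{r/2}=0$. Both $b$ and $y$ vanish on $\ker a$, so $b^{r+2}=ya^ry$.
\end{proof}

The point of the next estimate is that the exponent in its conclusion does not depend on $M$. From now on $C$ denotes a positive constant, which may change from line to line.

\begin{lemma}\label{l graded}
Let $k\ge1$ and $M\ge2k+2$, and let $(\tau_n)_{n\ge1}\subseteq(0,\frac12]$ satisfy $\tau_{n+1}\le\tau_n^M$. Let $(p_n)$ be mutually orthogonal projections on a Hilbert space $H$ with sum $1$, and put $c=\sum_n\tau_np_n$. Suppose that a bounded operator $z$ satisfies
$$z\ge c^{2M}\qquad\text{and}\qquad p_nzp_n\ge\tau_n^{2k}p_n\quad(n\ge1).$$
Then $c^2\le C\,(czc)^{1/(8k+8)}$.
\end{lemma}

\begin{proof}
Put $|\eta|=\|z^{1/2}\eta\|$, $R=\|z\|^{1/2}$, $P_n=p_1+\dots+p_n$, $P_0=0$ and $\tau_0=1$. Let $\eta=\eta'+\eta''$ with $\eta'\in P_{n-1}H$ and $\eta''\in p_nH$. Then
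$$\|\eta'\|\le\tau_{n-1}^{-M}\|c^M\eta\|\le\tau_n^{-1}|\eta|,\qquad \tau_n^k\|\eta''\|\le|\eta''|\le|\eta|+R\|\eta'\|.$$
Consequently
\begin{equation}\label{eq section}
\|\eta\|\le(2+R)\,\tau_n^{-k-1}|\eta|\qquad(\eta\in P_nH).
\end{equation}

The operator $w=czc$ is positive and injective. Let $\zeta$ be a unit vector, and put $\mu=\|w^{1/2}\zeta\|=|c\zeta|>0$. Since $\|c(1-P_n)\zeta\|\le\tau_{n+1}$, we can apply \eqref{eq section} to $cP_n\zeta$ and obtain, for all $n\ge0$,
\begin{align*}
\|c\zeta\|&\le(2+R)\tau_n^{-k-1}(\mu+R\tau_{n+1})+\tau_{n+1}\\
&\le C\big(\tau_n^{-k-1}\mu+\tau_{n+1}^{1/2}\big).
\end{align*}
The constant depends only on $R$. If $\mu\le1$, choose $n$ with $\tau_{n+1}^{2k+2}<\mu\le\tau_n^{2k+2}$. This gives
$$\|c\zeta\|\le C\mu^\gamma,\qquad\text{where }\gamma=1/(4k+4).$$
The same inequality is trivial if $\mu>1$.

Let $q_j$ be the spectral projection of $w$ for $(2^{-j-1},2^{-j}]$. These projections have sum $1$, and only finitely many with $j<0$ are non-zero. We have shown that $\|cq_j\|\le C2^{-j\gamma/2}$. Therefore $\sum_jcq_j(w|_{q_jH})^{-\gamma/4}q_j$ converges in norm to an operator $V$ with $c=Vw^{\gamma/4}$. Hence $c^2\le\|V\|^2w^{\gamma/2}$.
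\end{proof}

\section{Radical triple homomorphisms}

Throughout this section $J$ is a JB-algebra and $J_\CC=J\oplus iJ$. We let $F$ be a complex Banach space with a continuous Jordan triple product which is complex \emph{linear in all three variables}. The two examples we need are a complex Jordan-Banach algebra and the trilinear complexification of a real Jordan-Banach triple.\smallskip

We fix a triple homomorphism $T:J\to F$, and extend it to $J_\CC$ by complex linearity. We assume that $T$ is \emph{radical}, by which we mean that
$$\lim_n\|T(x^{2n+1})\|^{1/n}=0\qquad(x\in J).$$
Put
$$I=\{x\in J:Tx=0\},\qquad Y=\overline{T(J_\CC)},\qquad u_x=Q(Tx)|_Y\quad(x\in J).$$
The bounded operator $u_x$ depends only on $Tx$, and $u_xT=TU_x$. By density, $u_{U_xy}=u_xu_yu_x$ and $u_{x^n}=u_x^n$; for $x\ge0$ we also have $u_{x^s}u_{x^t}=u_{x^{s+t}}$.

For $x,y\in J$ we write $x\equiv y$ if $x-y\in I$, and $x\preceq y$ if $x\le y+\nu$ for some $\nu\in I$. Both relations are transitive, compatible with sums, and preserved by each $U_z$. Finally, $C_x$ denotes the closed complex subalgebra of $J_\CC$ generated by $x\in J$.\smallskip

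Recall that the \emph{separating space} $\sigma(\Lambda)$ of a linear map $\Lambda$ between Banach spaces is the closed space of all limits $\lim_n\Lambda x_n$ with $x_n\to0$. The stability lemma of Jewell and Sinclair \cite[Lemma 1]{JS} says the following: if $\Lambda A_n=R_n\Lambda$ for bounded operators $A_n$ and $R_n$, then the sequence of spaces $\overline{R_1\cdots R_n\sigma(\Lambda)}$ is eventually constant. Its use in $(b)$ and $(c)$ below is familiar from the theory of homomorphisms from C$^*$-algebras (see \cite[Chapter 5]{Dbook}).

\begin{lemma}\label{l basic}
\begin{enumerate}[$(a)$]
\item Each $u_x$ is quasinilpotent, and $f(x)\in I$ for every continuous real function $f$ vanishing near $0$. In particular, $I$ is dense in $J$.
\item For $x\in J_+$, the space $\overline{T(x^sC_x)}$ does not depend on $s>0$.
\item If $x\in J_+$ and $x^s\in I$ for some $s>0$, then $x^s\in I$ for all $s>0$.
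\item $x\preceq y$ if and only if $(x-y)_+\in I$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(a)$ We have $\|u_x^{2n+1}\|\le N(F)\|T(x^{2n+1})\|^2$, so $u_x$ is quasinilpotent. Choose a continuous $g$ with $g(0)=0$ and $gf=f$. Then $T(f(x))=u_{g(x)}^nT(f(x))\to0$.

$(b)$ By $(a)$, the map $T|_{C_x}$ has dense kernel, so its separating space is $Y_0=\overline{T(C_x)}$. The spaces $X_s=\overline{u_{x^s}Y_0}=\overline{T(x^{2s}C_x)}$ decrease as $s$ increases. Fix $s>0$, and let $s_n>0$ increase strictly to $s$. By the stability lemma, $X_{s_n}=X_{s_{n+1}}$ for some $n$. Put $\delta=s_{n+1}-s_n$. Applying $u_{x^\delta}$ repeatedly and taking closures, we get $X_{s_n+j\delta}=X_{s_n}$ for all $j\in\NN$. Hence $X_t=X_s$ for all $t\ge s$.

$(c)$ If $x^s\in I$, then $u_{x^s}=0$. By $(b)$, $T(x^tC_x)=\{0\}$ for all $t>0$, and so $x^{2t}\in I$.

$(d)$ Suppose that $h=x-y\le\nu\in I$, and put $b=U_{h_+}\nu\in I$. Then $0\le h_+^3\le b$. By Lemma \ref{l factor}$(a)$ and $(c)$ above, $h_+^3\in U_{b^{1/4}}J\subseteq I$. Hence $h_+\in I$. The converse is clear.
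\end{proof}

For $e\in J_+$ put $J_e=\overline{U_eJ}$. This is a JB-subalgebra which contains $e$ and $U_{e^{1/2}}J$, and $J_{e'}\subseteq J_e$ for every positive $e'\in J_e$. If $x\in J_+$ is orthogonal to $e$, then $U_x$ vanishes on $J_e$, because $\pm U_ey\le\|y\|e^2$. We consider the following property of $J$ or of a subalgebra:
\begin{equation}\tag{O}\label{O}
\text{of any two orthogonal positive elements, at least one lies in }I.
\end{equation}
Applying \eqref{O} to $(x-y)_+$ and $(y-x)_+$ shows that any two elements satisfy $x\preceq y$ or $y\preceq x$. The next proof is a gliding hump argument of Bade-Curtis type (compare \cite{BC} and \cite[Lemma 13]{FGP}).

\begin{lemma}\label{l corner}
If $T\ne0$, there is $e\in J_+\setminus I$ such that $J_e$ satisfies \eqref{O}.
\end{lemma}

\begin{proof}
Suppose not. Starting from any $e_0\in J_+\setminus I$, choose inductively orthogonal positive elements $x_n,e_n\in J_{e_{n-1}}\setminus I$. The $x_n$ are then mutually orthogonal. Put $y_n=x_n^{1/5}$ and $\lambda_n=n\|u_{y_n}\|/\|Tx_n\|$, noting that $u_{y_n}\ne0$. Since $I$ is dense, there are $v_n\equiv\lambda_ny_n$ with $\|U_{y_n}v_n\|\le2^{-n}$. The element $v=\sum_nU_{y_n}v_n$ satisfies $U_{y_n}v=U_{y_n}^2v_n\equiv\lambda_nx_n$. Thus $\lambda_n\|Tx_n\|\le\|u_{y_n}\|\,\|Tv\|$. This says that $n\le\|Tv\|$ for all $n$, which is absurd.
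\end{proof}

\begin{lemma}\label{l gap}
Let $b,w\in J_+$, $z\in J$, $r>0$ and $s>r+2$. If $b\le Cw^{1/r}$ and $w\equiv U_z(b^s)$, then $b\in I$.
\end{lemma}

\begin{proof}
By Lemma \ref{l factor}$(b)$, $b^{r+2}=U_yw\equiv U_yU_z(b^s)$ for some $y\in J_+$. Hence $V=u_{b^{r+2}}$ satisfies
$$V=u_yu_zu_{b^s}u_zu_y=(u_yu_z)\,V\,W,\qquad\text{where }W=u_{b^{s-r-2}}u_zu_y.$$
The operator $u_yu_z$ has the same spectral radius as $u_{y^{1/2}}u_zu_{y^{1/2}}=u_{z'}$, where $z'=U_{y^{1/2}}z$. So it is quasinilpotent. From $V=(u_yu_z)^nVW^n$ we get $V=0$. Thus $b^{3(r+2)}\in I$, and $b\in I$.
\end{proof}

We can now prove the division theorem.

\begin{theorem}\label{t division}
Suppose that $J$ satisfies \eqref{O}, and let $e\in J_+\setminus I$ with $\|e\|\le\frac12$. For each $m\in\NN$ there is $\ell\in\NN$ such that
$$x\in J_+,\quad x\preceq e^\ell\qquad\Longrightarrow\qquad U_ex\in U_{e^m}J+I.$$
\end{theorem}

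\begin{proof}
Put $k=2m+2$, $r=8k+8$, $M=r+4$ and $\ell=2M$.\smallskip

\emph{Step 1: concentrating $e$ on widely separated intervals.} Fix an integer $P$ with $2^P\ge M$. Put $\psi(\lambda)=\log_2\log_2(1/\lambda)$ for $0<\lambda\le\frac12$. Take a finite partition of unity on $\RR$ by continuous $P$-periodic functions, each supported in a set $(\alpha,\alpha+1)+P\mathbb Z$ with $0\le\alpha<P$. Since $e\notin I$, some member $\varphi$ of the partition has the property that $g(e)\notin I$, where $g(\lambda)=\lambda\varphi(\psi(\lambda))$. For the corresponding $\alpha$, put
$$\tau_n=\psi^{-1}(\alpha+nP),\qquad\Omega_n=[\tau_n^2,\tau_n]\qquad(n\ge1).$$
Then $\tau_{n+1}\le\tau_n^M$. By Lemma \ref{l basic}$(a)$ we may discard finitely many bumps of $g$. So we assume that the support of $g$ in $(0,\frac12]$ lies in the interior of $\Omega=\bigcup_n\Omega_n$. By \eqref{O},
\begin{equation}\label{eq agree}
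f_1(e)\equiv f_2(e)\quad\text{if }f_1,f_2\in C_0((0,\tfrac12],\RR)\text{ agree on the support of }g.
\end{equation}

Choose a continuous $\Phi:(0,\frac12]\to[0,1]$ which is $1$ on the support of $g$ and $0$ outside $\Omega$. Choose also $h\in C_0((0,\frac12],\RR)$ with $h(\lambda)\ge\lambda$ everywhere and $h=\tau_n$ on $\Omega_n$. Put $c=h(e)$.\smallskip

\emph{Step 2: the diagonal of $x$.} Let $x\in J_+$ with $x\preceq e^\ell$. Realize the JB-algebra $J'$ generated by $e$ and $x$ on a Hilbert space $H$. Let $p_n$ be the spectral projection of $e$ for $\Omega_n$, and let $p=\sum_np_n$. These projections need not belong to $J'$. However, $e\Phi(e)$ and all the $e\Phi(e)p_n$ do belong to $J'$. Put
$$x_1=U_{e\Phi(e)}x,\qquad d_n=p_nx_1p_n,\qquad d=\sum_nd_n,\qquad t=(c^{2k}-d)_+.$$
Since $\|d_n\|\le\tau_n^2\|x\|$, all these elements lie in $J'_+$. We have $x_1=px_1p$, and $t$ commutes with each $p_n$, with $tp_n=(\tau_n^{2k}p_n-d_n)_+$. By \eqref{eq agree},
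\begin{equation}\label{eq x1}
x_1\equiv U_ex\preceq e^{\ell+2}\le c^{2M}.
\end{equation}

\emph{Step 3: $t\notin I$.} Suppose that $t\in I$, and put
$$z=c^{2M}+(x_1-c^{2M})_++t.$$
By \eqref{eq x1} and Lemma \ref{l basic}$(d)$, $z\equiv c^{2M}$. Moreover, $z$ commutes with $p$, $z\ge c^{2M}$, and $z\ge x_1+t$. The last inequality gives $p_nzp_n\ge d_n+tp_n\ge\tau_n^{2k}p_n$. Put $w=U_cz$ and $b=c^2\Phi(e)$, both in $J'_+$. Lemma \ref{l graded}, applied on $pH$, yields
$$b\le c^2p\le Cw^{1/r}.$$
On the other hand, \eqref{eq agree} gives
$$w\equiv c^{2M+2}\equiv b^{M+1}=U_b(b^{M-1}).$$
Since $M-1>r+2$, Lemma \ref{l gap} shows that $b\in I$. But $e^2\le c^2\equiv b$, so $e\in I$ by Lemma \ref{l basic}. This is a contradiction.\smallskip

\emph{Step 4: removing the large part of the diagonal.} Let $\kappa:[0,\infty)\to[0,1]$ be continuous, with $\kappa=0$ on $[0,1]$ and $\kappa=1$ on $[2,\infty)$. Put $\chi_n=\kappa(\tau_n^{-2k}d_n)\in J'$. Then $\chi_n=p_n\chi_np_n$ and $\chi_nt=0$. The strong sum $\chi=\sum_n\chi_n$ commutes with $c$, and $\chi c^{1/2}=\sum_n\tau_n^{1/2}\chi_n$ is a positive element of $J'$ orthogonal to $t$. By Step 3 and \eqref{O}, $\chi c^{1/2}\in I$.

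The function $f(\lambda)=\lambda\Phi(\lambda)h(\lambda)^{-1/2}$ is continuous and tends to $0$ at $0$. We have $x_1=U_{c^{1/2}}U_{f(e)}x$. Therefore
$$x_2:=U_{c^{1/2}-\chi c^{1/2}}U_{f(e)}x=(1-\chi)x_1(1-\chi)$$
belongs to $J'_+$, and $x_2\equiv x_1\equiv U_ex$. Also $x_2=px_2p$, and
$$p_nx_2p_n=(1-\chi_n)^2d_n\le2\tau_n^{2k}p_n.$$
Since $ep_n\ge\tau_n^2p_n$, for every $\zeta\in H$ we obtain
\begin{align*}
\|x_2^{1/2}\zeta\|^2&\le2\Big(\sum_n\tau_n^k\|p_n\zeta\|\Big)^2\\
&\le2\Big(\sum_n\tau_n^2\Big)\sum_n\tau_n^{2k-2}\|p_n\zeta\|^2\le C\langle e^{k-1}\zeta,\zeta\rangle.
\end{align*}
Thus $x_2\le Ce^{2m+1}$. By Lemma \ref{l factor}$(a)$, $x_2\in U_{e^m}J$.
\end{proof}

\begin{corollary}\label{c filtration}
In the setting of Theorem \ref{t division}, let $S_j\subseteq J_\CC$ be the complex span of $\{x\in J_+:x\preceq e^j\}$. Then, for all $j\in\NN$,
$$e^jC_e\subseteq S_j\qquad\text{and}\qquad\{J_\CC,S_{4j},J_\CC\}\subseteq S_j.$$
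Moreover, for each $m\in\NN$ there is $\ell\in\NN$ with $T(U_eS_\ell)\subseteq u_e^mY$.
\end{corollary}

\begin{proof}
The first inclusion is clear, and the last assertion follows from Theorem \ref{t division}. For the second inclusion, by polarization and the positivity of $U_y$, it suffices to show that $U_y(e^{4j})\preceq e^j$ for all $y\in J$. If this fails, then \eqref{O} gives $e^j\preceq U_y(e^{4j})$. So there is $w\ge e^j$ with $w\equiv U_y(e^{4j})$. Lemma \ref{l gap}, with $b=e^j$, $r=1$ and $s=4$, now gives $e\in I$, a contradiction.
\end{proof}

\section{Homomorphisms with closed range}

So far we have assumed nothing about the size of the range. It enters through the hypothesis of the next theorem, in which we keep the notation of Section 3.

\begin{theorem}\label{t core}
Let $T:J\to F$ be a radical triple homomorphism such that $u_xY\subseteq T(J_\CC)$ for every $x\in J_+$. Then $T=0$.
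\end{theorem}

\begin{proof}
Suppose that $T\ne0$. Take $e$ as in Lemma \ref{l corner}, scaled so that $\|e\|\le\frac12$. We have
$$u_eY=u_{e^{1/2}}u_{e^{1/2}}Y\subseteq T(U_{e^{1/2}}J_\CC)\subseteq T(J_e+iJ_e).$$
After replacing $J$ by $J_e$, we may therefore assume that $J$ satisfies \eqref{O}, that $e\notin I$, and that
\begin{equation}\label{eq lift}
u_eY\subseteq T(J_\CC).
\end{equation}

Let $X$ be the Banach space $\overline{T(eC_e)}$, and put $\xi_0=T(e^3)\in X$. Define a continuous multilinear map $\Gamma:X\times Y^3\to Y$ by
$$\Gamma(\xi;\eta_1,\eta_2,\eta_3)=u_e\big\{u_e\eta_1,\{u_e^2\xi,Te,u_e\eta_3\},u_e\eta_2\big\}.$$
Let $G_n$ be the set of all $\xi\in X$ such that $T(e^{55})$ lies in the closure of
$$\{\Gamma(\xi;\eta_1,\eta_2,\eta_3):\|\eta_1\|,\|\eta_2\|,\|\eta_3\|\le n\}.$$
Each $G_n$ is closed. We claim that
\begin{equation}\label{eq cover}
X=\bigcup_nG_n\ \cup\ \bigcup_n(2\xi_0-G_n).
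\end{equation}

For $s=s_1+is_2\in J_\CC$, put $s^*=s_1-is_2$ and
$$w(s)=U_e\{s,e,s^*\}=U_e(U_{s_1}e+U_{s_2}e)\in J_+.$$
Given $\xi\in X$, use \eqref{eq lift} to write $u_e\xi=Tv$ with $v\in J_\CC$, and put $s=U_ev$. For the point $2\xi_0-\xi$ we may use $2e^5-v$ and $2e^7-s$ in place of $v$ and $s$. The map $w$ is real quadratic, so
$$w(s)+w(2e^7-s)=2e^{17}+2w(s-e^7)\ge2e^{17}.$$
By \eqref{O}, either $e^{17}\preceq w(s)$, or $w(s)\preceq e^{17}$ and then $e^{17}\preceq w(2e^7-s)$. Replacing $\xi$ by $2\xi_0-\xi$ if necessary, assume the first alternative. Lemma \ref{l factor}$(b)$, with $r=1$, gives $y\in J_+$ such that $e^{51}\equiv U_yw(s)$. Hence
$$e^{55}\equiv U_eU_eU_yU_e\{s,e,s^*\}=U_eU_{U_ey}\{s,e,s^*\}.$$
That is, $T(e^{55})=\Gamma(\xi;Ty,Ty,T(v^*))$. This proves \eqref{eq cover}.\smallskip

By Baire's theorem, some $G_n$ has non-empty interior in $X$. Take $\ell$ from Corollary \ref{c filtration} for $m=56$. By Lemma \ref{l basic}$(b)$, $G_n$ contains a point $\xi=Tf$ with $f\in e^{16\ell}C_e$. Given $\eta_1,\eta_2,\eta_3\in Y$, use \eqref{eq lift} to write $u_e\eta_j=Tv_j$. Since $e$ and $e^4f$ operator commute,
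$$\{e^4f,e,v_3\}=\{e,e^4f,v_3\}\in\{J_\CC,S_{16\ell},J_\CC\}\subseteq S_{4\ell}.$$
Applying Corollary \ref{c filtration} again, we get
$$\Gamma(\xi;\eta_1,\eta_2,\eta_3)\in T\big(U_e\{v_1,S_{4\ell},v_2\}\big)\subseteq T(U_eS_\ell)\subseteq u_e^{56}Y.$$

Give $u_e^{56}Y$ the complete norm of $Y/\ker u_e^{56}$. By the closed graph theorem, the trilinear map $\Gamma(\xi;\cdot,\cdot,\cdot)$ is separately continuous into this Banach space, and so it is bounded. As $\xi\in G_n$, there is thus a \emph{bounded} sequence $(\omega_j)$ in $Y$ with $u_e^{56}\omega_j\to T(e^{55})$. By \eqref{eq fund}, on $Y$ we have
$$u_e^{55}=Q(T(e^{55}))=\lim_ju_e^{56}\,Q(\omega_j)\,u_e^{56}.$$
Consequently $\|u_e^{55}\eta\|\le C\|u_e^{56}\eta\|$ for all $\eta\in Y$. Iterating, with the same constant $C$,
$$\|u_e^{55}\eta\|\le C^j\|u_e^{55+j}\eta\|\qquad(j\in\NN).$$
Since $u_e$ is quasinilpotent, $u_e^{55}=0$. Then $e^{111}\in I$, so $e\in I$, which is a contradiction.
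\end{proof}

We can now solve Problem $(Q)$.

\begin{theorem}\label{t main}
Let $T:E\to F$ be a triple homomorphism from a (complex) JB$^*$-triple or a (real) J$^*$B-triple into a normed Jordan triple. Then $T$ is continuous if and only if $T(E)$ is complete. In particular, if $F$ is a Jordan-Banach triple, then $T$ is continuous if and only if it has closed range.
\end{theorem}

\begin{proof}
If $T$ is continuous, then $T(E)$ is closed in the completion of $F$ by \cite[Corollary 7]{FGP}. For the converse we may assume that $F=T(E)$ is a real Jordan-Banach triple.\smallskip

We first show that $\ker T$ is closed. Its closure $K$ is a triple ideal of $E$. Let $a\in K$, and let $J\subseteq\overline{Q(a)E}\subseteq K$ be the JB-algebra given by Lemma \ref{l JB}. For $x\in J$ and $\varepsilon>0$, there is $x'\in E$ with $Tx'=Tx$ and $\|x'\|<\varepsilon$. Lemma \ref{l radius}, applied to $x'$, gives $\limsup_n\|T(x^{2n+1})\|^{1/n}\le\varepsilon^2$. So $T|_J$, regarded as a map into the trilinear complexification of $F$, is radical.

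Let $x\in J_+$ and $e=x^{1/3}$. Every $\eta\in\overline{T(J)}$ has the form $Tv$ with $v\in E$. On $\overline{T(J)}$ we have $u_x=u_e^3=\frac12(u_e^2+u_{e^2})u_e$. Hence, by \eqref{eq sym},
$$u_x\eta=\tfrac12\,T\big((Q(e)^2+Q(e^2))Q(e)v\big)\in T(J).$$
Since $Y=\overline{T(J)}\oplus i\overline{T(J)}$, Theorem \ref{t core} applies and gives $Ta=0$. Thus $\ker T=K$.\smallskip

Now let $x\in E$. The closed ideal $E_x\cap K$ of $E_x=C_0(S,\RR)$ consists of the functions vanishing on some relatively closed set $S'\subseteq S$. Put $\rho=\sup(S'\cup\{0\})$, so that $\operatorname{dist}(x,K)\le\rho$. The map $T$ induces a triple monomorphism on $C_0(S',\RR)$, which is bounded below by \cite[Theorem 17]{FGP}. Therefore
$$\rho^{2n+1}\le C\|(Tx)^{[2n+1]}\|\le C\,N(F)^n\|Tx\|^{2n+1}\qquad(n\in\NN).$$
It follows that $\operatorname{dist}(x,K)\le N(F)^{1/2}\|Tx\|$. So the bijection $E/K\to F$ induced by $T$ has a bounded inverse. By the open mapping theorem, $T$ is continuous.
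\end{proof}

\begin{corollary}
A triple ideal $I$ of a JB$^*$-triple or a J$^*$B-triple $E$ is closed if and only if $E/I$ admits a complete norm making the triple product continuous. Any such norm is equivalent to the quotient norm.
\end{corollary}

\begin{proof}
If $I$ is closed, the quotient norm has this property. Conversely, given such a norm, apply Theorem \ref{t main} and the open mapping theorem to the quotient map.
\end{proof}

A homomorphism on a C$^*$-algebra or a JB$^*$-algebra need not respect any involution, so Theorem \ref{t main} does not apply to it directly. Theorem \ref{t core} covers this case too.

\begin{theorem}\label{t JB*}
Every Jordan homomorphism from a JB$^*$-algebra onto a complex Jordan-Banach algebra is continuous.
\end{theorem}

\begin{proof}
Let $\theta:A\to B$ be such a map, and let $K=\overline{\ker\theta}$. A closed ideal of a JB$^*$-algebra is $*$-invariant, and the quotient by it is a JB$^*$-algebra \cite{PPR}. The self-adjoint part $J$ of $K$ is thus a JB-algebra with $J_\CC=K$.

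For $x\in J$ we have $\theta(x)=\theta(x')$ for elements $x'\in A$ of arbitrarily small norm. Homomorphisms do not increase the spectral radius, so $\theta(x)$ is quasinilpotent. Hence $\theta|_J$ is radical. Moreover, $U_{\theta(x)}B=\theta(U_xA)\subseteq\theta(K)$. Theorem \ref{t core} gives $\theta(K)=\{0\}$, so $\ker\theta=K$. The induced bijection $A/K\to B$ is bounded below by \cite[Theorem 1]{Ben} or \cite[Theorem 10]{PRR}. It is therefore continuous, by the open mapping theorem.
\end{proof}

\begin{corollary}\label{c C*}
Every epimorphism from a real or complex C$^*$-algebra onto a Banach algebra is continuous.
\end{corollary}

\begin{proof}
In the complex case, apply Theorem \ref{t JB*} to the products $x\circ y=\frac12(xy+yx)$. In the real case, first complexify both algebras and the epimorphism.
\end{proof}

\end{document}
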